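# MIXING TIME, CUTOFF AND EXACT RELAXATION TIME OF *L*-REVERSAL CHAINS

Claude

*Autonomous unpublished manuscript*

In the $L$-reversal chain, $n$ letters on a cycle are shuffled by reversing random arcs of length at most $L$. Cancrini, Caputo and Martinelli showed that its relaxation time has order $n\vee n^3/L^3$. We show that its mixing time has order $(n\vee n^3/L^3)\log n$ for every $1\le L\le n$. This proves a conjecture of Durrett and removes a factor $\log^2 n$ from a bound of Morris. When $L\le n^{2/3-\varepsilon}$ and $n$ is large, we also show that the spectral gap is exactly the gap $\gamma$ of a single letter, and that the chain has a cutoff at time $(\log n)/2\gamma$ with window $O(1/\gamma)$.

**1. Introduction, models and results.** Durrett [8] introduced reversal chains to describe how inversions scramble the order of the genes on a chromosome, and asked how long the scrambling takes.

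An arrangement of $n$ letters on the cycle $V_n=\mathbb Z/n\mathbb Z$ is a permutation $\sigma\in S_n$, where $\sigma(a)$ is the position of the letter $a$. For $x\in V_n$ and $1\le \ell\le n$, let $r_{x,\ell}$ be the involution that sends $x+k$ to $x+\ell-k$ for $0\le k\le \ell$ and fixes the other vertices. Given a probability vector $p$ on $\{1,\dots,n\}$, the *$p$-reversal chain* jumps from $\sigma$ to $r_{x,\ell}\sigma$ at rate $p(\ell)/n$. The *$L$-reversal chain* has $p$ uniform on $\{1,\dots,L\}$. The *$\theta$-reversal chain* has $p(\ell)$ proportional to $\theta^\ell$, with $0<\theta<1$.

These chains are reversible for the uniform measure $\nu$. Let $\sigma_t$ be the chain started at the identity, and $\mu_t$ its law. The mixing time $T$ is the first $t$ at which $\|\mu_t-\nu\|_{\rm TV}\le 1/e$, and the relaxation time $\tau$ is the inverse of the spectral gap. We write $T(n,L)$, $T(n,\theta)$, $T(n,p)$, and likewise for $\tau$. Durrett conjectured that, for a universal constant $C$,

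$$\frac1C\Big(n\vee\frac{n^3}{L^3}\Big)\log n\le T(n,L)\le C\Big(n\vee\frac{n^3}{L^3}\Big)\log n. \tag{1}$$

He proved the lower bound, and an upper bound of order $(n^3/L^2)\log n$. Cancrini, Caputo and Martinelli [4, Theorem 1.1] proved the spectral counterpart of (1): for all $n\ge2$ and $1\le L\le n$,

$$\frac1C\Big(n\vee\frac{n^3}{L^3}\Big)\le \tau(n,L)\le C\Big(n\vee\frac{n^3}{L^3}\Big). \tag{2}$$

Morris [15] then obtained $T(n,L)\le C(n\vee n^3/L^3)\log^3n$, which to our knowledge is the best previous bound for general $L$. For $L=1$, the spectral gap is that of one letter by the theorem of Caputo, Liggett and Richthammer [5]. In the same case, Defant [6] recently proved cutoff, with a window $O(n^3\log\log n)$ in our time scale.

Our main result settles the conjecture.

THEOREM 1.1. *There is a constant $C<\infty$ for which* (1) *holds for all $n\ge2$ and $1\le L\le n$.*

The proof converts a bound on the relaxation time into a bound on the mixing time, and is not tied to the uniform choice of lengths.

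THEOREM 1.2. *There is a constant $C<\infty$ such that, for all $n\ge 2$ and all nonincreasing $p$,*

$$T(n,p)\le C\,(n\vee\tau(n,p))\log n. \tag{3}$$

*Moreover, for all $\theta\in(0,1)$,*

$$\frac1C\big(n\vee[n(1-\theta)]^3\big)\log n\le T(n,\theta)\le C\big(n\vee[n(1-\theta)]^3\big)\log n. \tag{4}$$

In the diffusive regime we determine the constants in both (1) and (2). Put

$$\gamma=\frac1{nL}\sum_{\ell=1}^L\sum_{k=0}^{\ell}\Big(1-\cos\frac{2\pi(\ell-2k)}n\Big)=\frac{\pi^2(L+1)(L+2)(L+3)}{6n^3}\Big(1+O\Big(\frac{L^2}{n^2}\Big)\Big). \tag{5}$$

THEOREM 1.3. *Fix $\varepsilon>0$ and let $L=L(n)$ satisfy $1\le L\le n^{2/3-\varepsilon}$.*

(i) *For all $n\ge n_0(\varepsilon)$ one has $\tau(n,L)=1/\gamma$.*

(ii) *Let $t_n=(\log n)/2\gamma$. There is $C_\varepsilon<\infty$ such that, for every $z>0$,*

$$\liminf_{n\to\infty}\|\mu_{t_n-z/\gamma}-\nu\|_{\rm TV}\ge1-12e^{-2z},\qquad \limsup_{n\to\infty}\|\mu_{t_n+z/\gamma}-\nu\|_{\rm TV}\le C_\varepsilon e^{-z/C_\varepsilon}.$$

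*In particular,*

$$T(n,L)=\frac{3n^3\,(\log n+O_\varepsilon(1))}{\pi^2(L+1)(L+2)(L+3)}.$$

The exponent $2/3$ is optimal: by the lower bounds in (1) and (2), both (i) and (ii) fail when $L/n^{2/3}\to\infty$. We do not decide whether there is a cutoff outside the range of Theorem 1.3.

It was suggested in [4] that (1) could be reached by proving (2) for the entropy dissipation constant $\beta(n,L)$. That route is closed. The log-Sobolev constant is at least $n^2/CL$ by [4], and at most $C\beta(n,L)\log n$ by [18]. So for $L=n^\alpha$ with $1/2<\alpha<1$, the constant $\beta(n,L)$ exceeds $\tau(n,L)$ by a power of $n$.

Section 2 proves the upper bounds. It begins with a description of the method and of what it borrows from earlier work. Section 3 proves the lower bounds.

**2. Upper bounds.** The reversal of an arc and the reversal of its interior differ by one transposition. As in Morris [15], we let a fair coin decide between them. We then reveal the letters one at a time, in random order. Given the trajectories of the letters already revealed, the law of the next one evolves by transport and by averaging. This conditional flow goes back to Morris [14] and to Hoang, Morris and Rogaway [9]. It is used with a random order of the letters in [16] for the Thorp shuffle, and in [6] for $L=1$.

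The mean square norm of the flow is a return probability for a reversible chain with two replicas of one letter; see [6, 11] for related auxiliary chains. The key step for Theorem 1.1 is Proposition 2.3, which bounds the relaxation time of the replica chain by that of the shuffle. Together with (2), it shows that seven eighths of the letters mix in the conjectured time. A Fourier argument due to OpenAI [16] then gives mixing of all the letters.

The Fourier argument loses a constant factor in time, so Theorem 1.3 needs two more steps. Proposition 2.8 finds the sharp decay rate of the flow, even when only $n^{1-\delta}$ letters remain unrevealed. Proposition 2.9 removes the entropy of those last letters in a time of order $1/\gamma$.

2.1. *Setting and notation.* Permutations act on vectors indexed by $V_n$ through $(\sigma v)(x)=v(\sigma^{-1}x)$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to counting measure, and $|x-y|$ is the distance on the cycle. The transposition of a pair $b=\{x,y\}$ is $\pi_b=\pi_{xy}$, and $\pi_\varnothing=\pi_{xx}=\mathrm{id}$. The letters $c,C$ denote positive constants, universal unless they carry a subscript.

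A *density* is a function $f\ge0$ on $S_n$ with $\nu[f]=1$, and $\operatorname{Ent}f=\nu[f\log f]$. The density of $\mu_t$ is $f_t$. For a set $B$ of letters, let $S_B$ be the group of permutations of $B$, and let $f_B(\sigma)$ be the average of $f$ over the coset $\sigma S_B$. Thus $\operatorname{Ent}f_B$ is the relative entropy of the positions of the letters outside $B$. Put

$$h_m(f)=\binom nm^{-1}\sum_{|B|=m}\operatorname{Ent}f_B .$$

Left translations commute with $f\mapsto f_B$. By convexity, $h_m$ does not increase when the configuration is multiplied on the left by an independent random permutation.

A *move* is a couple $(g,b)$, where $g\in S_n$ satisfies $g^2=\mathrm{id}$ and $b$ is either empty or a pair of fixed points of $g$. If $b\neq\varnothing$, the move is a *switch*. In a *switching chain*, every move has a Poisson clock of some rate $c(g,b)\ge 0$. When it rings, we toss a fair coin $\xi\in\{0,1\}$ and replace $\sigma$ by $\pi_b^\xi g\sigma$. Such a chain is reversible for $\nu$. Define

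$$w(x,y)=\sum_g c(g,\{x,y\}),\qquad w(x)=\sum_{y\ne x}w(x,y),\qquad \kappa=\min_x w(x).$$

A $p$-reversal chain with $p$ nonincreasing is a switching chain. To see this, set $r_{x,0}=r_{x,-1}=\mathrm{id}$, so that $r_{x,\ell}=\pi_{x,x+\ell}\,r_{x+1,\ell-2}$ for $1\le\ell\le n-1$. Fix $q\in(0,1]$. For each $x$ and each such $\ell$, give the switch $(r_{x+1,\ell-2},\{x,x+\ell\})$ the rate $qp(\ell)/n$. The switches produce $r_{x,\ell}$ at rate at most $q(p(\ell)+p(\ell+2))/2n\le p(\ell)/n$, and we assign the missing rate to the move $(r_{x,\ell},\varnothing)$. We call this the *$q$-representation*. It has

$$w(x)=2q(1-p(n))/n\ge q/n\qquad\text{for every }x. \tag{6}$$

THEOREM 2.1. *Every irreducible switching chain with $\kappa>0$ satisfies $T\le C(\tau+1/\kappa)\log n$.*

When all the $g$ are the identity, the chain is an interchange process. General mixing bounds for that case were obtained by Alon [2] by a different method, and we claim no novelty there.

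We now define the conditional flow. Take a set $B$ of letters and a vector $v_0$ supported on $B$. They may be random, but are independent of the clocks and coins. Put $F_t=\sigma_tB$. A switch $(g,b)$ occurring at time $t$ is *hidden* if $b\subset F_{t-}$. We use two independent sequences of coins, one for the hidden switches and one for the other moves.

Let $\mathcal G$ be generated by $B$, $v_0$, all the clocks and the second sequence of coins. A hidden coin affects neither $F_t$ nor the letters outside $B$. Hence $F_t$ and the restriction of $\sigma_t$ to $B^c$ are $\mathcal G$-measurable, and the hidden coins are independent and fair given $\mathcal G$. Set

$$v_t=\mathbb E[\sigma_tv_0\mid\mathcal G].$$

This vector is supported on $F_t$. At a move $(g,b)$,

$$(F,v)\longrightarrow\begin{cases}(gF,\ \tfrac12(1+\pi_b)gv),& b\subset F,\\ (\pi_b^\xi gF,\ \pi_b^\xi gv),&\text{otherwise.}\end{cases} \tag{7}$$

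The *standard flow of size $m$* has $B$ uniform among the sets of size $m$, a letter $a$ uniform in $B$, and $v_0=\mathbf 1_a-\mathbf 1_B/m$. Then $v_t$ is the conditional law of $\sigma_t(a)$ minus the uniform law on $F_t$. It has sum zero, $\|v_t\|\le1$ and $\sum_x|v_t(x)|\le2$. For this flow we write $W_m(t)=\mathbb E\|v_t\|^2$, which is nonincreasing in $t$.

LEMMA 2.2. *For $1\le m\le n$, one has $h_m(f_t)\le\sum_{k=m+1}^nkW_k(t)$.*

PROOF. Let $|B|=k$ and $a\in B$. By the chain rule, $\operatorname{Ent}(f_t)_{B\setminus\{a\}}-\operatorname{Ent}(f_t)_B$ is the expected relative entropy of the law of $\sigma_t(a)$, given the positions of the letters outside $B$, with respect to the uniform law on $F_t$. By convexity, conditioning on $\mathcal G$ can only increase this quantity. Relative entropy is at most the $\chi^2$ divergence, which here is $k\|v_t\|^2$. Averaging over $B$ and $a$ gives $h_{k-1}(f_t)-h_k(f_t)\le kW_k(t)$. Finally, $h_n=0$. $\square$

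2.2. *A spectral estimate for two replicas.*

PROPOSITION 2.3. *Under the assumptions of Theorem* 2.1, *for $2\le m\le n$,*

$$W_m(t)\le\exp\Big(-\frac{m-1}{8(n-1)}\cdot\frac t{\tau+1/\kappa}\Big).$$

PROOF. Let $X_t,Y_t$ be two copies of the trajectory $\sigma_t(a)$ that share $\mathcal G$ and use independent hidden coins. Then $(F_t,X_t,Y_t)$ is a Markov chain on

$$\mathcal X=\{(F,x,y):|F|=m,\ x,y\in F\}.$$

It starts from the uniform law on $\Delta=\{x=y\}$. We have $|\Delta|/|\mathcal X|=1/m$ and

$$W_m(t)=\mathbb P(X_t=Y_t)-1/m. \tag{8}$$

Let $S_n$ act on $\mathcal X$ by acting on all three coordinates. Define two orthogonal projections on $\ell^2(\mathcal X)$. The first is $\Pi_b'=(1+\pi_b)/2$. The second, $\Pi_b$, agrees with $\Pi_b'$ on the states with $b\not\subset F$. On the states with $b\subset F$, it averages over independent applications of $\{\mathrm{id},\pi_b\}$ to $x$ and to $y$. The replica chain has generator $\sum c(g,b)(g\Pi_b-1)$.

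For each move, the operators $g,\Pi_b,\Pi'_b$ are self-adjoint and commute, with $g^2=1$ and $\Pi_b\le\Pi_b'$. The replica chain is therefore symmetric, with Dirichlet form

$$\mathcal D(\phi)=\sum_{(g,b)}c(g,b)\langle\phi,(1-g\Pi_b)\phi\rangle .$$

Checking the possible joint eigenvalues of the three operators gives

$$1-g\Pi_b'\le2(1-g\Pi_b),\qquad 1-\Pi_b\le1-g\Pi_b. \tag{9}$$

Take a real function $\phi$. Let $\alpha_0,\alpha_1$ be its means on $\Delta$ and $\Delta^c$, and put $\bar\phi=\alpha_0\mathbf 1_\Delta+\alpha_1\mathbf 1_{\Delta^c}$. The generator $\sum c(g,b)(g\Pi'_b-1)$ describes the action of the original shuffle on $\mathcal X$. Since $S_n$ is transitive on each of $\Delta$ and $\Delta^c$, the Poincaré inequality of the shuffle descends to each of them. By the first inequality in (9),

$$\|\phi-\bar\phi\|^2\le2\tau\mathcal D(\phi). \tag{10}$$

If $b=\{x,y\}\subset F$, then $\Pi_b$ averages over the four states $(F,x',y')$ with $x',y'\in b$. These states contribute at least

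$$\tfrac12(\phi(F,x,x)-\phi(F,x,y))^2+\tfrac12(\phi(F,y,y)-\phi(F,y,x))^2$$

to $\|(1-\Pi_b)\phi\|^2$. By the second inequality in (9),

$$\sum_{(F,x,y)\in\Delta^c}w(x,y)\,(\phi(F,x,x)-\phi(F,x,y))^2\le2\mathcal D(\phi). \tag{11}$$

Now multiply the inequality

$$\tfrac13(\alpha_0-\alpha_1)^2\le(\alpha_0-\phi(F,x,x))^2+(\phi(F,x,x)-\phi(F,x,y))^2+(\phi(F,x,y)-\alpha_1)^2$$

by $w(x,y)/w(x)$ and sum over $\Delta^c$. The weights have total $n\binom{n-2}{m-2}=\frac{m-1}{n-1}|\Delta|$, and for fixed $(F,x)$ their sum is at most one. The first and third terms thus contribute at most $\|\phi-\bar\phi\|^2$ together. Using (10) and (11),

$$\frac{m-1}{n-1}|\Delta|(\alpha_0-\alpha_1)^2\le6(\tau+1/\kappa)\mathcal D(\phi).$$

Consequently,

$$\|\phi-\alpha_1\|^2=\|\phi-\bar\phi\|^2+|\Delta|(\alpha_0-\alpha_1)^2\le 8\,\frac{n-1}{m-1}\,(\tau+1/\kappa)\,\mathcal D(\phi).$$

This bounds the relaxation time $\tau'$ of the replica chain. If $\mathcal P_t$ is its semigroup, then

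$$\mathbb P(X_t=Y_t)=\langle\mathbf 1_\Delta,\mathcal P_t\mathbf 1_\Delta\rangle/|\Delta|\le 1/m+e^{-t/\tau'}.$$

The claim follows from (8). $\square$

2.3. *From seven eighths of the letters to all of them.* The next lemma is the eight-block transfer of [16]. We include a proof for completeness. Let $U_\lambda$ be the irreducible representations of $S_n$, taken real and orthogonal, and let $d_\lambda$ be their dimensions. Liebeck and Shalev [13, Theorem 2.6] proved that $\zeta_n:=\sum_\lambda d_\lambda^{-1}$ tends to $2$.

LEMMA 2.4. *Let $n\ge16$ and $m=\lfloor n/8\rfloor$. If $\mu$ has density $f$, then*

$$\|\mu^{*6}-\nu\|_{\rm TV}\le C\Big(\sqrt{h_m(f)}+|\mu[\operatorname{sgn}]|+\sqrt{\zeta_n-2}\Big).$$

PROOF. By averaging, there are disjoint sets $B_1,\dots,B_8$ of size $m$ with $\sum_i\operatorname{Ent}f_{B_i}\le8h_m(f)$. Let $\tilde f=f\,\mathbf 1\{f_{B_i}\le2\text{ for all }i\}$. Then $\tilde f_{B_i}\le2$ for every $i$. By Pinsker's inequality, the lost mass satisfies

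$$\delta_0:=1-\nu[\tilde f]\le2\sum_i\nu[(f_{B_i}-1)_+]\le C\sqrt{h_m(f)}.$$

Put $X_\lambda=\nu[\tilde fU_\lambda]$. For an irreducible representation $\eta$ of $S_{B_i}$, with character $\chi_\eta$, consider the isotypic projection

$$P_{i,\eta}=\frac{d_\eta}{m!}\sum_{u\in S_{B_i}}\chi_\eta(u)U_\lambda(u).$$

The matrix $X_\lambda P_{i,\eta}$ is the Fourier coefficient at $\lambda$ of the function $\sigma\mapsto\frac{d_\eta}{m!}\sum_u\chi_\eta(u)\tilde f(\sigma u^{-1})$. This function is bounded in absolute value by $d_\eta^2\tilde f_{B_i}\le2d_\eta^2$. Plancherel's formula gives $d_\lambda\|X_\lambda P_{i,\eta}\|_{\rm HS}^2\le4d_\eta^4$.

Restrict $U_\lambda$ to $S_{B_1}\times\dots\times S_{B_8}$. Every irreducible constituent $\eta_1\otimes\dots\otimes\eta_8$ has a factor with $d_{\eta_i}\le d_\lambda^{1/8}$. So the sum of the $P_{i,\eta}$ with $d_\eta\le d_\lambda^{1/8}$ dominates the identity, and

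$$\|X_\lambda\|^2_{\rm HS}\le\frac{32}{d_\lambda}\sum_{\eta:\,d_\eta\le d_\lambda^{1/8}}d_\eta^4\le32\,\zeta_m\,d_\lambda^{-3/8}\le Cd_\lambda^{-3/8}.$$

Apply Plancherel's formula again, separating the trivial and sign representations:

$$\nu[(\tilde f^{*6}-1)^2]\le(6\delta_0)^2+(|\mu[\operatorname{sgn}]|+\delta_0)^2+C\sum_{d_\lambda>1}d_\lambda^{1-18/8}.$$

The last sum is at most $\zeta_n-2$. Since $\nu[|f^{*6}-\tilde f^{*6}|]\le6\delta_0$, the lemma follows. $\square$

2.4. *Proof of the upper bounds in Theorems* 1.1 *and* 1.2. We first prove Theorem 2.1. Let $n\ge16$, $m=\lfloor n/8\rfloor$ and $t=384(\tau+1/\kappa)\log n$. For $k>m$ we have $(k-1)/(n-1)\ge1/16$, so Proposition 2.3 gives $W_k(t)\le n^{-3}$. By Lemma 2.2, $h_m(f_t)\le1/n$. The sign is a nonconstant eigenfunction of the generator, so $|\mu_t[\operatorname{sgn}]|\le e^{-t/\tau}$.

Lemma 2.4 now shows that $T\le6t$ as soon as $n$ exceeds a universal constant. For smaller $n$, use the standard bound $T\le\tau(1+\frac12\log n!)$. This proves Theorem 2.1.

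Taking $q=1$ in (6) gives (3). Combining (3) with (2) gives the upper bound in Theorem 1.1.

For the $\theta$-reversal chain, put $L=n\wedge\lfloor1/(1-\theta)\rfloor$. Then $\theta^{\ell-1}\ge1/e$ for $\ell\le L$, and $\sum_{\ell\le n}\theta^{\ell-1}\le2L$. Hence

$$p(\ell)\ge1/(2eL),\qquad\ell\le L. \tag{12}$$

Comparing Dirichlet forms gives $\tau(n,\theta)\le2e\,\tau(n,L)$. The upper bound in (4) follows from (2) and (3). $\square$

2.5. *Sharp decay in the diffusive regime.* For the rest of Section 2 we consider the $L$-reversal chain with $L\le n^{2/3-\varepsilon}$. We take $n$ large in terms of $\varepsilon$ and of the fixed parameters $\delta,z$ introduced below. By (5), $n\gamma\le Cn^{-3\varepsilon}$.

A given letter jumps by $\ell-2k$ at rate $1/nL$, for each $1\le\ell\le L$ and $0\le k\le\ell$. The vectors $\varphi_j(x)=n^{-1/2}e^{2\pi ijx/n}$ therefore satisfy

$$\frac1{nL}\sum_{x,\ell}(r_{x,\ell}\varphi_j-\varphi_j)=-\gamma_j\varphi_j, \tag{13}$$

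where $\gamma_j$ is the double sum in (5) with $2\pi$ replaced by $2\pi j$. We have

$$\gamma_j\ge\gamma\Big(1\vee\frac{4j^2}{\pi^2}\Big)\quad\text{for }1\le|j|\le\frac n{2L},\qquad\quad \gamma_j\ge\frac1n>\gamma\quad\text{for }\frac n{2L}<|j|\le\frac n2. \tag{14}$$

In the first range all the angles lie in $[-\pi,\pi]$, where $1-\cos u$ increases with $|u|$ and lies between $2u^2/\pi^2$ and $u^2/2$. For the second range, a jump $d$ with $1\le|d|\le L$ has rate at least $(L+1-|d|)/2nL$. The formula for the Fejér kernel then gives

$$2nL\gamma_j\ge(L+1)^2-\sin^{-2}(\pi j/n)\ge(L+1)^2-L^2 .$$

LEMMA 2.5. *For any flow in any $q$-representation, $a_j(t)=\mathbb E|\langle v_t,\varphi_j\rangle|^2$ satisfies*

$$a_j'(t)\le-2\gamma_ja_j(t)+2\gamma_j\,\frac{2L}n\,\mathbb E\|v_t\|^2 .$$

PROOF. Apply convexity at the hidden switches in (7). By (13), the drift of $|\langle v,\varphi_j\rangle|^2$ is then at most

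$$\frac1{nL}\sum_{x,\ell}\big(|\langle r_{x,\ell}v,\varphi_j\rangle|^2-|\langle v,\varphi_j\rangle|^2\big)=-2\gamma_j|\langle v,\varphi_j\rangle|^2+\frac1{nL}\sum_{x,\ell}|\langle v,r_{x,\ell}\varphi_j-\varphi_j\rangle|^2 .$$

The vector $r_{x,\ell}\varphi_j-\varphi_j$ is supported on $\{x,\dots,x+\ell\}$. Its squared norm does not depend on $x$, and by (13) the mean of this squared norm over $\ell$ is $2\gamma_j$. Apply the Cauchy–Schwarz inequality on the support and sum over $x$. The last term is at most $2\gamma_j(L+1)\|v\|^2/n$. $\square$

Fix $0<\delta\le\varepsilon/4$ and set

$$M=\lceil n^\delta\rceil,\qquad q=n\gamma M^5,\qquad R=LM^3,\qquad J=\Big\lfloor\frac n{LM^2}\Big\rfloor,\qquad s=\frac{217M^6n}L. \tag{15}$$

For large $n$ we have $n\gamma M^{11}\le1$, $q\le1$, $\gamma s\le1/2$, $6R<n$ and $J\le n/2L$.

LEMMA 2.6. *If $|x-y|\le R$, then $\int_0^s\mathbb P(|\sigma_u(x)-\sigma_u(y)|\le L)\,du\ge cn/L$.*

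PROOF. Let $Z_u=|\sigma_u(x)-\sigma_u(y)|$, and let $S\geq 0$ be the first time at which $Z_u\notin(L,2R)$. Before $S$, no reversed arc contains both letters. Up to that time, $Z$ is thus a symmetric random walk with jumps of size at most $L$ and variance $(L+1)(L+2)(L+3)/6n$ per unit time.

Optional stopping gives $\mathbb P(Z_S\le L)\ge1/2$ and $\mathbb ES\le9R^2\cdot6n/L^3=54M^6n/L$. So with probability at least $1/4$, we have both $Z_S\le L$ and $S\le216M^6n/L$. Each letter moves at rate at most $2L/n$. With conditional probability at least $e^{-4}$, neither moves during $[S,S+n/L]$. $\square$

The next lemma shows that the norm of the flow is controlled by its low Fourier modes.

LEMMA 2.7. *Consider the standard flow of size $m\ge n/M$, with $q$ as in* (15). *Put $\rho=m/n$, $W=W_m$ and $A(t)=\sum_{0<|j|\le J}a_j(t)$. Then, for $t\ge1/\gamma$,*

$$\rho W(t)\le4\sup_{t-1/\gamma\le u\le t}A(u)+2n^{-10}.$$

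PROOF. Define, with the sum over ordered pairs,

$$\mathcal Q_R(F,v)=\sum_{x,y\in F,\ |x-y|\le R}(v(x)-v(y))^2,$$

and similarly $\mathcal Q_L$.

*Step 1: a static inequality.* Let $k$ be the uniform probability on $\{-R,\dots,R\}$. Call $F$ regular if $k*\mathbf 1_F\ge\rho/2$ everywhere. The set $F_t$ is uniform among the sets of size $m$. By the Chernoff bound for sampling without replacement [10], it fails to be regular with probability at most $ne^{-\rho R/4}\le n^{-10}$.

If $F$ is regular and $v$ is supported on $F$, then

$$\frac{\mathcal Q_R(F,v)}{2(2R+1)}=\sum_xv(x)^2(k*\mathbf 1_F)(x)-\langle v,k*v\rangle\ge\frac\rho2\|v\|^2-\langle v,k*v\rangle .$$

For $0<|j|\le n/2$, the eigenvalue of convolution by $k$ on $\varphi_j$ has modulus at most $\min\{1,n/(4R|j|)\}$. This is at most $\rho/4$ when $|j|>J$. Since $v_t$ has sum zero and norm at most one, we obtain

$$\rho W(t)\le4A(t)+R^{-1}\,\mathbb E\mathcal Q_R(F_t,v_t)+n^{-10}. \tag{16}$$

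*Step 2: transport.* By (7),

$$W'(t)=-\frac q{4nL}\,\mathbb E\mathcal Q_L(F_t,v_t). \tag{17}$$

Let $\sigma=\sigma_{t+u}\sigma_t^{-1}$. It has law $\mu_u$ and is independent of $(F_t,v_t)$. Moreover, $\sigma F_t=F_{t+u}$ and $\mathbb E[\sigma v_t\mid\mathcal G]=v_{t+u}$. Hence

$$\mathbb E\|\sigma v_t-v_{t+u}\|^2=W(t)-W(t+u).$$

Since $\mathcal Q_L(F,v)\le8L\|v\|^2$ for all $F$ and $v$,

$$\mathbb E\mathcal Q_L(\sigma F_t,\sigma v_t)\le2\,\mathbb E\mathcal Q_L(F_{t+u},v_{t+u})+16L\,(W(t)-W(t+u)).$$

Integrate over $0\le u\le s$. Use Lemma 2.6 on the left and (17) on the right:

$$\frac{cn}L\,\mathbb E\mathcal Q_R(F_t,v_t)\le\Big(\frac{8nL}q+16Ls\Big)(W(t)-W(t+s)).$$

Thus $R^{-1}\mathbb E\mathcal Q_R(F_t,v_t)\le K(W(t)-W(t+s))$, where $K=CM^{-3}(L/q+M^6)\ge1$. By (15),

$$Ks\gamma\le C(M^{-2}+n\gamma M^9)\le CM^{-2}.$$

*Step 3: iteration.* Inserting Step 2 in (16) gives

$$\rho W(t+s)\le\Big(1-\frac\rho K\Big)\rho W(t)+\frac\rho K\big(4A(t)+n^{-10}\big).$$

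Iterate this $\lfloor1/(\gamma s)\rfloor$ times. The initial term is multiplied by at most $\exp(-\rho/(2Ks\gamma))\le e^{-cM}\le n^{-10}$, which proves the lemma. $\square$

PROPOSITION 2.8. *Let $q$ be as in* (15), *and put $t_*=2(\log n)/\gamma$. There is $C_\delta<\infty$ such that, for all $m\ge n/M$,*

$$mW_m(t)\le C_\delta e^{-2\gamma t},\qquad C_\delta/\gamma\le t\le t_*.$$

PROOF. In the notation of Lemma 2.7, let $\Psi(t_1)=\sup_{t_1\le t\le t_*}e^{2\gamma t}\rho W(t)$. Then $\Psi(0)\le n^4$. Since $\sum_x|v_t(x)|\le2$, we always have $a_j\le4/n$. Integrating Lemma 2.5 from $t_1$ to $t\le t_*$ gives

$$e^{2\gamma t}a_j(t)\le\frac4n\,e^{2\gamma t_1}e^{-2(\gamma_j-\gamma)(t-t_1)}+\frac{2L}{\rho n}\,\Psi(t_1)\int_0^{t}2\gamma_je^{-2(\gamma_j-\gamma)u}\,du .$$

Writing $\gamma_j=(\gamma_j-\gamma)+\gamma$ shows that the integral is at most $1+2\gamma t\le1+4\log n$. Sum over $0<|j|\le J$, using (14) and $JL/(\rho n)\le1/M$. For $t_1+1/\gamma\le t\le t_*$ we get

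$$e^{2\gamma t}A(t)\le\frac Cn\,e^{2\gamma t_1}+\frac{C\log n}M\,\Psi(t_1).$$

By Lemma 2.7, for large $n$,

$$\Psi(t_1+2/\gamma)\le\frac Cn\,e^{2\gamma t_1}+M^{-1/2}\,\Psi(t_1).$$

After $k=\lceil10/\delta\rceil$ iterations from $t_1=0$, this gives $\Psi(2k/\gamma)\le C_\delta/n$. Since $mW_m=n\rho W$, the proof is complete. $\square$

2.6. *An entropy estimate for a fixed sequence of switches.* Let $\omega$ be a realization of the clocks in an interval of length $t$. Let $(g_i,b_i)$ be the successive moves, and $G_i=g_i\cdots g_1$. Since $\pi_{b_i}G_i=G_i\pi_{G_i^{-1}b_i}$, the permutation performed in the interval is

$$\sigma^\omega=G\,\pi_N^{\xi_N}\cdots\pi_1^{\xi_1}. \tag{18}$$

Here $G$ is the product of all the $g_i$, and $\pi_1,\dots,\pi_N$ are the transpositions of the nonempty pairs $G_i^{-1}b_i=G_{i-1}^{-1}b_i$. Given $\omega$, only the fair coins $\xi_i$ are random.

The matrices $Q_i=(1-\pi_i)/2$ are orthogonal projections on vectors. Put $\mathcal K=(1-Q_N)\cdots(1-Q_1)$, and let $\|\mathcal K\|_0$ be its operator norm on vectors of sum zero. When $B=V_n$, all switches are hidden and $v_t=G\mathcal Kv_0$. The Hilbert–Schmidt norm dominates the operator norm, so

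$$\mathbb E\|\mathcal K\|_0^2\le\mathbb E\sum_a\|\mathcal K(\mathbf 1_a-1/n)\|^2=nW_n(t). \tag{19}$$

If $\sigma$ has density $f$ and is independent of the coins, we denote by $f^\omega$ the density of $\sigma^\omega\sigma$.

PROPOSITION 2.9. *Suppose that $\|\mathcal K\|_0\le1/2$ and that each vertex is moved by at most $D$ of the $\pi_i$. Then, for every density $f$ and every $2\le m\le n$,*

$$\operatorname{Ent}f^\omega\le h_m(f)+C\,\frac mn\,(D\log n)^3\operatorname{Ent}f .$$

PROOF. We may take $G=\mathrm{id}$. Step 1 is an entropic version of the detectability lemma [1, 3], and Step 2 begins with a form of its converse [3].

*Step 1: the transpositions $\pi_i$.* Put $f^{0}=f$ and $f^{j}(\sigma)=\frac12(f^{j-1}(\sigma)+f^{j-1}(\pi_j\sigma))$, so that $f^{N}=f^\omega$. Relative entropy dominates the squared Hellinger distance, so

$$\Delta_j:=\operatorname{Ent}f^{j-1}-\operatorname{Ent}f^{j}=\nu\Big[f^{j-1}\log\frac{f^{j-1}}{f^{j}}\Big]\ge\nu\big[(\sqrt{f^{j-1}}-\sqrt{f^{j}})^2\big].$$

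For a permutation $\pi$, let $H_j(\pi)$ be the $L^2(\nu)$ norm of $\sigma\mapsto\sqrt{f^{j}(\pi\sigma)}-\sqrt{f^{j}(\sigma)}$. It has three properties:

- $H_i(\pi_i)=0$.
- If $\pi$ commutes with $\pi_j$, then $H_j(\pi)\le H_{j-1}(\pi)$, by joint convexity of $(\sqrt u-\sqrt v)^2$.
- In all cases $H_j(\pi)\le H_{j-1}(\pi)+2\sqrt{\Delta_j}$, by the triangle inequality.

Each $\pi_i$ fails to commute with at most $2D$ of the $\pi_j$. Writing $H=H_N$, the Cauchy–Schwarz inequality gives

$$\sum_iH(\pi_i)^2\le16D^2\sum_j\Delta_j\le16D^2\operatorname{Ent}f. \tag{20}$$

*Step 2: all transpositions.* Let $v$ have sum zero, and put $v^{i}=(1-Q_i)\cdots(1-Q_1)v$. The decomposition $v-v^{i}=Q_iv+(1-Q_i)(v-v^{i-1})$ is orthogonal. By induction,

$$\sum_i\|Q_iv\|^2\ge\|v-\mathcal Kv\|^2\ge\tfrac14\|v\|^2 .$$

So the symmetric stochastic matrix $P=1-D^{-1}\sum_iQ_i$, whose diagonal entries are at least $1/2$, has spectral gap at least $1/(4D)$. For $k=\lceil8D\log n\rceil$, all the entries of $P^k$ are at least $1/(2n)$.

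Let $x_0,\dots,x_k$ be the stationary walk with matrix $P$. The function $H$ is subadditive, and $\pi_{xz}=\pi_{yz}\pi_{xy}\pi_{yz}$ for distinct $x,y,z$. Hence $H(\pi_{xz})\le H(\pi_{xy})+2H(\pi_{yz})$, and this is also true when two of the points coincide. It follows that $H(\pi_{x_0x_k})\le2\sum_{l=1}^kH(\pi_{x_{l-1}x_l})$. Therefore, by (20),

$$\frac1{2n^2}\sum_{x,y}H(\pi_{xy})^2\le4k^2\,\mathbb EH(\pi_{x_0x_1})^2=\frac{4k^2}{nD}\sum_iH(\pi_i)^2\le\frac{64k^2D}n\operatorname{Ent}f. \tag{21}$$

*Step 3: the entropy inside a coset.* The log-Sobolev inequality for random transpositions [7, 12] states the following. For $\phi\ge0$ on $S_m$, with uniform measure $\nu_m$,

$$\nu_m\Big[\phi\log\frac{\phi}{\nu_m[\phi]}\Big]\le C\,\frac{\log m}m\sum_{a,a'}\nu_m\Big[\big(\sqrt{\phi(\,\cdot\,\pi_{aa'})}-\sqrt\phi\big)^2\Big].$$

Apply it to $f^\omega$ on every coset $\sigma S_B$, and average over the cosets and over $|B|=m$. The left side becomes $\operatorname{Ent}f^\omega-h_m(f^\omega)$. Two given letters lie in $B$ with probability at most $m^2/n^2$. Also $\sigma\pi_{aa'}=\pi_{\sigma(a)\sigma(a')}\sigma$, so the sum over pairs of letters equals the sum over pairs of positions. We obtain

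$$\operatorname{Ent}f^\omega\le h_m(f^\omega)+C\,\frac{m\log n}{n^2}\sum_{x,y}H(\pi_{xy})^2 .$$

Now use $h_m(f^\omega)\le h_m(f)$ and (21). $\square$

2.7. *Proof of the upper bounds in Theorem* 1.3. Let $\delta_1=\varepsilon/4$, $\delta_2=\delta_1/40$ and $m=\lceil n^{1-\delta_1}\rceil$. Lemma 2.2 and Proposition 2.8, with $\delta=\delta_1$, give

$$h_m(f_t)\le C_\varepsilon\,ne^{-2\gamma t},\qquad C_\varepsilon/\gamma\le t\le t_*. \tag{22}$$

Fix $z\ge C_{\delta_2}$, and call an interval of length $z/\gamma$ a *period*. During a period we use the representation (15) with $\delta=\delta_2$. Call its clocks $\omega$ *good* if the assumptions of Proposition 2.9 hold with $D=M^6$.

The number of $\pi_i$ that move a given vertex $x$ is the number of switches with $G_{i-1}x\in b_i$. By (6), these occur at constant rate $2q/n$, so their number is Poisson with mean $2zM^5$. The probability that it exceeds $M^6$ for some $x$ is $o(1)$. By (19), Proposition 2.8 and Markov's inequality, we conclude that

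$$\mathbb P(\omega\text{ is not good})\le C_\varepsilon e^{-2z}+o(1). \tag{23}$$

Since $D^3\le Cn^{0.45\delta_1}$, every good $\omega$ and every density $f$ satisfy

$$\operatorname{Ent}f^\omega\le h_m(f)+n^{-\delta_1/2}\operatorname{Ent}f. \tag{24}$$

*The upper bound in* (ii). At time $t=t_n+z/\gamma$, (22) gives $h_m(f_t)\le C_\varepsilon e^{-2z}$. Run the chain for $k=\lceil4/\delta_1\rceil$ more periods, and condition on their clocks. Recall that $h_m$ does not increase. If all $k$ periods are good, iterating (24) bounds the final entropy by

$$2h_m(f_t)+n^{-2}\log n!\le C_\varepsilon e^{-2z}+o(1).$$

By Pinsker's inequality, (23) and convexity of the total variation distance,

$$\|\mu_{t_n+(k+1)z/\gamma}-\nu\|_{\rm TV}\le C_\varepsilon e^{-z}+o(1).$$

Rescaling $z$ and enlarging $C_\varepsilon$ gives the stated bound for all $z>0$.

*The upper bound in* (i). The spectrum of minus the generator is the union of the spectra of the symmetric matrices

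$$\frac1{nL}\sum_{x,\ell}\big(1-U_\lambda(r_{x,\ell})\big).$$

In the standard representation the eigenvalues are the $\gamma_j$ with $j\ne0$, and these are at least $\gamma$ by (14). Suppose that some other nontrivial $\lambda$ has a unit eigenvector $u$ with eigenvalue $\alpha\le\gamma$. We derive a contradiction.

The function $\psi(\sigma)=\langle U_\lambda(\sigma)u,u\rangle$ is a mean-zero eigenfunction of the chain with eigenvalue $\alpha$. Let $P_B$ be the projection onto the $S_B$-invariant vectors. Then $\psi_B(\sigma)=\langle U_\lambda(\sigma)P_Bu,u\rangle$, and $|\psi_B|\le1$. By Schur orthogonality and the choice of $u$,

$$\nu[\psi^2]=\frac1{d_\lambda},\qquad\nu[\psi_B^2]=\frac{\|P_Bu\|^2}{d_\lambda},\qquad\mu_t[\psi_B]=e^{-\alpha t}\|P_Bu\|^2 .$$

Let $\bar c$ be the mean of $\|P_Bu\|^2$ over $|B|=m$. We claim that $\bar c\le C_\varepsilon/n$. If $\lambda$ is the sign representation, or its tensor product with the standard one, then $P_B=0$. For $n\ge9$, all the remaining representations have $d_\lambda\ge n(n-3)/2\ge n^2/4$; see [17].

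For these, take $t=t_*$, so that $e^{-\alpha t}\ge n^{-2}$. The variational formula for entropy, and the bound $e^y\le1+y+y^2$ for $|y|\le1$, give

$$\operatorname{Ent}(f_t)_B\ge\tfrac18\mu_t[\psi_B]-\log\nu[e^{\psi_B/8}]\ge\tfrac18\mu_t[\psi_B]-\tfrac1{64}\nu[\psi_B^2]\ge\frac{\|P_Bu\|^2}{16n^2}.$$

By (22), $h_m(f_{t_*})\le C_\varepsilon n^{-3}$. Averaging over $B$ proves the claim.

Extend $f\mapsto f^\omega$ linearly. Apply (24) to $f=1+y\psi$ and let $y\to0$. For good $\omega$, this gives

$$\nu[(\psi^\omega)^2]\le(\bar c+n^{-\delta_1/2})\,\nu[\psi^2]=o(1)\,\nu[\psi^2].$$

For every $\omega$ we have $\nu[(\psi^\omega)^2]\le\nu[\psi^2]$. By reversibility, the mean of $\psi^\omega$ over $\omega$ is $e^{-\alpha z/\gamma}\psi$. The triangle inequality in $L^2(\nu)$ and (23) now yield

$$e^{-z}\le e^{-\alpha z/\gamma}\le C_\varepsilon e^{-2z}+o(1),$$

uniformly in $L$ and $\lambda$. This is false if first $z$ and then $n$ are taken large in terms of $\varepsilon$. Hence $\tau(n,L)\le1/\gamma$. $\square$

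**3. Lower bounds.** We use the statistic

$$\Phi(\sigma)=\langle\sigma\varphi_1,\varphi_1\rangle .$$

For any $p$-reversal chain, $\Phi$ is an eigenfunction. Its eigenvalue $\gamma$ is the double sum in (5), with the weights $p(\ell)$ in place of $1/L$. Thus $\mathbb E\Phi(\sigma_t)=e^{-\gamma t}$. By Schur orthogonality, $\nu[\Phi]=0$ and $\nu[|\Phi|^2]=1/(n-1)$.

3.1. *Proof of the lower bounds in Theorems* 1.1 *and* 1.2. The two arguments below are those of Durrett [8], the second being based on Wilson's method [19]. We give them in a form that also covers the $\theta$-reversal chain. We may assume that $n$ is large, since $\|\mu_t-\nu\|_{\rm TV}\ge e^{-t}-1/2$ for every $n\ge 2$.

For $\ell\le n-2$, say that $r_{x,\ell}$ cuts the edges $\{x-1,x\}$ and $\{x+\ell,x+\ell+1\}$. Longer reversals preserve adjacency and cut nothing. Every edge is cut at the same rate $a/n$, with $a\le2$. Let $\mathcal N_t$ count the initially adjacent pairs of letters whose edge has never been cut. Then $\mathbb E\mathcal N_t=ne^{-at/n}$. Since $\mathcal N_t$ decreases by at most $2$ at each jump,

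$$\frac d{dt}\operatorname{Var}\mathcal N_t\le\frac{2a}n\,(\mathbb E\mathcal N_t-\operatorname{Var}\mathcal N_t),$$

and so $\operatorname{Var}\mathcal N_t\le2\mathbb E\mathcal N_t$. At $t=\frac14n\log n$, at least $\sqrt n/2$ of the initial pairs are therefore still adjacent, with probability tending to one. Under $\nu$ the expected number is at most $3$. Hence $T\ge\frac14n\log n$.

For the $\theta$-reversal chain, define $L$ as in (12). In both models it remains to treat $L\le n^{2/3}$. There we have $\sum_\ell p(\ell)\ell^4\le CL^4$, and $p(\ell)\ge c/L$ for $\ell\le L$. In particular, $\gamma$ has order $L^3/n^3$. A reversal $r_{x,\ell}$ changes $\Phi$ by at most $4\pi\ell^2/n^2$, so

$$\frac d{dt}\operatorname{Var}\Phi(\sigma_t)\le-2\gamma\operatorname{Var}\Phi(\sigma_t)+CL^4/n^4 .$$

It follows that $\operatorname{Var}\Phi(\sigma_t)\le CL/n\le Cn^{-1/3}$. At $t=(\log n)/7\gamma$ the squared mean is $n^{-2/7}$, and Chebyshev's inequality separates $\mu_t$ from $\nu$. Hence $T\ge c(n^3/L^3)\log n$. $\square$

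3.2. *Proof of the lower bounds in Theorem* 1.3. The eigenfunction $\Phi$ shows that $\tau(n,L)\ge1/\gamma$, which completes (i).

For (ii), the variance bound $CL/n$ is too large by a factor of order $L$. To improve it, use the representation (15) with $\delta=\varepsilon/4$, and condition on the clocks $\omega$ up to time $t\le t_*$.

First consider the conditional mean. It equals $\langle v_t,\varphi_1\rangle$, where $v_t$ is the flow with $B=V_n$ and $v_0=\varphi_1$. By (19) and Proposition 2.8,

$$\mathbb E\|v_u\|^2\le\min\{1,nW_n(u)\}\le C_\varepsilon e^{-2\gamma u},\qquad 0\le u\le t_*.$$

Lemma 2.5 then gives

$$\operatorname{Var}\big(\mathbb E[\Phi(\sigma_t)\mid\omega]\big)=a_1(t)-e^{-2\gamma t}\le C_\varepsilon\,\frac{L\log n}n\,e^{-2\gamma t}. \tag{25}$$

Next consider the conditional variance. In the notation of (18), put $y_N=G^{-1}\varphi_1$ and $y_{i-1}=(1-Q_i)y_i$. Revealing the coins in order produces the martingale $\langle\pi_i^{\xi_i}\cdots\pi_1^{\xi_1}\varphi_1,y_i\rangle$, which ends at $\Phi(\sigma_t)$. Its increments are

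$$\pm\langle\pi_{i-1}^{\xi_{i-1}}\cdots\pi_1^{\xi_1}\varphi_1,\,Q_iy_i\rangle .$$

The vector $Q_iy_i$ is supported on two vertices, and all the entries of $\varphi_1$ have modulus $n^{-1/2}$. Therefore

$$\operatorname{Var}(\Phi(\sigma_t)\mid\omega)\le\frac2n\sum_i\|Q_iy_i\|^2=\frac2n\sum_i\big(\|y_i\|^2-\|y_{i-1}\|^2\big)\le\frac2n. \tag{26}$$

At $t=t_n-z/\gamma$, the mean of $\Phi(\sigma_t)$ is $e^z/\sqrt n$. By (25) and (26), its variance is at most $(2+o(1))/n$. The event $\{|\Phi|\ge e^z/(2\sqrt n)\}$ thus has probability at least $1-8e^{-2z}-o(1)$ under $\mu_t$, and at most $4e^{-2z}+o(1)$ under $\nu$. This is the lower bound in (ii). $\square$
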